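\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\disk}{\operatorname{disk}}
\newcommand{\cone}{\operatorname{cone}}

\title{Planar Metrics Can Be Embedded with Subpolynomial Distortion\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite metric is \emph{planar} if its distances are realized by an edge-weighted planar graph, possibly with additional vertices. Dhar, Kar, Kisfaludi-Bak, Le, Lewandowski, and W\k{e}grzycki recently proved that recognizing planar metrics is NP-hard, even for polynomially bounded integer distances. Their algorithms, including the approximate one, take exponential time. In polynomial time, nothing better was known than the distortion $n-1$ of a minimum spanning tree.

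We show that their hardness result cannot be amplified to any polynomial gap, unless $\mathrm{P}=\mathrm{NP}$. Given only the distance matrix of an $n$-point planar metric with polynomially bounded integer distances, we construct in deterministic polynomial time a planar graph on the same $n$ points with distortion $n^{o(1)}$. For distances in $\{1,\ldots,\Delta\}$, the distortion is $(n\Delta)^{O(1/\log\log\log n)}$.

The algorithm has two parts. The first applies to every metric. It finds a spanning tree that is a minor of every graph realizing the metric and that has sparse partitions at all scales. The second part adds the missing edges by testing clustered planarity.
\end{abstract}

\section{Introduction}

Shortest-path metrics of planar graphs have much better decompositions than general metrics, and many algorithms rely on this. These algorithms start from the graph. If we are given only a table of distances, as in network tomography, then we first have to find a planar graph that explains the table.

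A metric space $(X,d)$ is a \emph{planar metric} if there is an edge-weighted planar graph $G$ with $X\subseteq V(G)$ and $d_G(x,y)=d(x,y)$ for all $x,y\in X$. The vertices outside $X$ are \emph{Steiner points}. More generally, $G$ has \emph{distortion} at most $\alpha$ if $d(x,y)\le d_G(x,y)\le \alpha\, d(x,y)$ for all $x,y\in X$. In 2002, Linial and Rabinovich~\cite{Mat} asked for the complexity of recognizing planar metrics. Dhar et al.~\cite{DKKLLW} answered that the problem is NP-hard. Under the Exponential Time Hypothesis, it has no $2^{o(n)}$-time algorithm, even when the distances are integers bounded by a polynomial in $n=|X|$. They also gave an algorithm that achieves distortion $1+\epsilon$ in time exponential in $n(\log n/\epsilon)^{O(1)}$.

Most uses of a metric embedding tolerate some distortion, so the hardness of exact recognition leaves the algorithmic problem open.

\begin{question}\label{q:main}
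Given the distance matrix of a planar metric, can we find a planar graph of small distortion in polynomial time?
\end{question}

Positive results are known for smaller classes of graphs. Tree metrics~\cite{Buneman}, outerplanar metrics~\cite{ChenTan}, and Okamura--Seymour metrics, including directed ones~\cite{LTY}, can be recognized exactly in polynomial time. For trees, there are also approximation algorithms. For example, B\u{a}doiu, Indyk, and Sidiropoulos~\cite{BIS} achieve distortion $(c\log n)^{O(\sqrt{\log\Delta})}$, where $c$ is the optimal distortion and $\Delta$ is the spread. Chepoi et al.~\cite{CDNRV} give a constant-factor approximation for embedding unweighted graphs into outerplanar graphs. For planar metrics, we know of no earlier polynomial-time guarantee better than $O(\min\{n,\Delta\})$, which is achieved by a minimum spanning tree or a star.

A good solution without Steiner points always exists. By the Steiner point removal theorem of Chang et al.~\cite{CCLMST}, every planar realization has a minor on $X$ with distortion $O(1)$. However, this theorem and its predecessors~\cite{KKN,Filtser} construct the minor from the realizing graph, which is the object that is NP-hard to find. The distance matrix does not say which shortest paths cross, or on which side of a cycle a point lies.

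\subsection{Our Results}

We answer Question~\ref{q:main} with subpolynomial distortion, for metrics in the range of distances where the hardness result of~\cite{DKKLLW} holds.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that takes an $n$-point metric $(X,d)$ with distances in $\{1,\ldots,\Delta\}$, runs in time $(n+\log\Delta)^{O(1)}$, and either
\begin{itemize}[nosep]
\item outputs a planar graph with vertex set $X$ and distortion $(n\Delta)^{O(1/\log\log\log n)}$, or
\item correctly reports that $(X,d)$ is not planar.
\end{itemize}
In particular, for a planar metric with $\Delta=n^{O(1)}$, it finds a planar graph of distortion $n^{o(1)}$.
\end{theorem}

Thus, a gap version of metric planarity testing is tractable. (Inputs of bounded size can be handled by the exact algorithm of~\cite{DKKLLW}.)

\begin{corollary}\label{cor:gap}
Fix $c,\epsilon>0$. Among metrics with distances in $\{1,\ldots,n^c\}$, one can distinguish in polynomial time the planar metrics from those that have distortion more than $n^{\epsilon}$ in every planar graph.
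\end{corollary}

Theorem~\ref{thm:main} has three limitations. The exponent tends to zero very slowly, the bound depends on $\Delta$, and the algorithm may reject a metric that is only close to planar. We leave open whether polylogarithmic or constant distortion can be achieved in polynomial time.

Our proof starts from a simple way of learning something about a graph that we cannot see. Give every point a \emph{height} $h(x)\in\mathbb{R}$, and put
\[
d_h(x,y)=d(x,y)+h(x)+h(y).
\]
Let $T_h$ be the minimum spanning tree of the complete graph on $X$ with respect to $d_h$. If $|h(x)-h(y)|<d(x,y)$ for all $x\ne y$, then $T_h$ is a minor of \emph{every} graph realizing $(X,d)$. This is a weighted version of the classical fact that the Euclidean minimum spanning tree lies in the Delaunay triangulation~\cite{SH,Toussaint}. It is also closely related to the anti-Monge inequality of~\cite{DKKLLW}.

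We are free to choose the heights. Our main technical result, which does not use planarity, chooses them so that the tree is useful at all scales.

\begin{theorem}\label{thm:tree}
Let $(X,d)$ be any $n$-point metric with distances in $\{1,\ldots,\Delta\}$, where $n$ exceeds an absolute constant. In time $(n+\log\Delta)^{O(1)}$, we can compute heights $h$ and integers $k,\Lambda$ with $100k^2\le\Lambda\le(n\Delta)^{O(1/\log\log\log n)}$ such that:
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} $|h(x)-h(y)|\le(1-\Lambda^{-2})\,d(x,y)$ for all $x,y\in X$.
\item\label{T2} For every $\rho\ge1$, we can compute a partition of $X$ such that every ball of radius $\rho$ meets at most $k$ parts, and any two points in the same part are at distance at most $\Lambda^3\rho$ in $T_h$.
\end{enumerate}
\end{theorem}

The partitions in~\ref{T2} are sparse partitions in the sense of Jia et al.~\cite{JLNRS}. Busch et al.~\cite{BCFHHR} construct hierarchies of such partitions with polylogarithmic parameters, and use them to build universal Steiner trees. The additional difficulty here is that our tree must be of the form $T_h$.

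Given the tree, it remains to add a short connection between every two nearby parts. We cannot tell which edges are safe to add, so we do not choose them directly. For each pair of nearby parts, we find a small set of points that meets both parts and is guaranteed to be connected in the hidden graph. Sparsity lets us merge these sets into a laminar family of sets that are still small. Making all of them connected, while keeping the graph planar, reduces to \emph{clustered planarity}, which Fulek and T\'oth~\cite{FT} showed to be in P. Section~\ref{sec:algorithm} gives this argument, and Section~\ref{sec:tree} proves Theorem~\ref{thm:tree}.

\paragraph{On notation.}
In every graph with vertex set $X$, including $T_h$, an edge $xy$ has length $d(x,y)$. Such a graph never shortens a distance. Balls and diameters refer to $d$, and logarithms are to base $2$. The \emph{bid} of a point $p$ at a point $x$ is
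\[
f_p(x)=h(p)+d(p,x).
\]
To break ties, we number the points and regard the $i$-th height as increased by $2^i\eta$, for an infinitesimal $\eta>0$. Distinct pairs then have distinct $d_h$-values, so $T_h$ is unique.

\section{The Embedding Algorithm}\label{sec:algorithm}

If $n$ is bounded by a constant, we output a minimum spanning tree. Otherwise, the algorithm takes the three steps below. The last step uses the following lemma, whose proof we delay to Section~\ref{subsec:completion}. Recall that a family of sets is \emph{laminar} if any two of its sets are nested or disjoint.

\begin{lemma}\label{lm:completion}
Given a tree $T$ on $X$ and a laminar family $\cF$ of nonempty subsets of $X$, we can find in polynomial time a planar graph $H\supseteq T$ on $X$ in which every set of $\cF$ induces a connected subgraph, or decide that there is none.
\end{lemma}

\paragraph{Step 1: The tree.}
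Compute $h,k,\Lambda$ and $T=T_h$ by Theorem~\ref{thm:tree}. For each \emph{scale} $i=0,1,\ldots,\lceil\log_\Lambda\Delta\rceil$, let $\cQ_i$ be the partition in~\ref{T2} for $\rho=\Lambda^{i+3}$.

\paragraph{Step 2: Witnesses and clusters.}
Consider an unordered pair of distinct parts of $\cQ_i$. If it is possible to pick $x$ in one part and $y$ in the other with $d(x,y)\le\Lambda^i$, fix one such pair $(x,y)$ as the \emph{witness} of these two parts at scale $i$. Its \emph{cone} is
\[
\cone(x,y)=\{p\in X : f_p(x)\le f_y(x)\}.
\]
The cone contains $y$, and by~\ref{T1} it contains $x$. The \emph{clusters of scale $i$} are the connected components of the hypergraph on $X$ whose hyperedges are the cones of all witnesses of scale at most $i$. The clusters of all scales form a laminar family $\cF$.

\paragraph{Step 3: The graph $H$.}
Apply Lemma~\ref{lm:completion} to $T$ and $\cF$. If it returns a graph $H$, output $H$. Otherwise, report that the metric is not planar.

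\medskip
These steps take polynomial time. Theorem~\ref{thm:main} follows from the next two lemmas.

\begin{lemma}\label{lm:completeness}
If $(X,d)$ is planar, then Step 3 finds a graph $H$.
\end{lemma}

\begin{lemma}\label{lm:soundness}
Any graph $H$ found in Step 3 has distortion at most $\Lambda^8$.
\end{lemma}

\subsection{Completeness}

\begin{proof}[Proof of Lemma~\ref{lm:completeness}]
Let $G$ be a planar graph realizing $(X,d)$. We may assume that $G$ is connected and, after contracting edges of length zero, that its edge lengths are positive. Extend the bids to $V(G)$ by $f_p(v)=h(p)+d_G(p,v)$. Assign each vertex to the point of $X$ with the lowest bid at that vertex, breaking ties by the perturbed heights.

By~\ref{T1}, each point of $X$ is assigned to itself. If $v$ is assigned to $p$, then so is every vertex on a shortest path from $v$ to $p$, since along this path no bid falls faster than $f_p$. Thus, the vertices assigned to each point form a connected cell. Contracting the cells gives a planar graph $D$ on $X$. We show that $D$ contains $T$ and that every cluster is connected in $D$.

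Let $x,p\in X$, let $v$ lie on a shortest path from $x$ to $p$ in $G$, and let $z$ be the point to which $v$ is assigned. Then
\begin{equation}\label{eq:voronoi}
f_z(x)\le f_z(v)+d_G(v,x)\le f_p(v)+d_G(v,x)=f_p(x).
\end{equation}
For the perturbed heights, the middle inequality is strict unless $z=p$.

Suppose that $xp$ is an edge of $T$ and that $z\notin\{x,p\}$. By~\eqref{eq:voronoi} and its version with $x$ and $p$ exchanged, the perturbed values satisfy $d_h(x,z)<d_h(x,p)$ and $d_h(p,z)<d_h(x,p)$. Then $xp$ is the heaviest edge of a triangle, so it cannot belong to the minimum spanning tree. Hence a shortest path from $x$ to $p$ visits only the cells of $x$ and $p$, and $xp$ is an edge of $D$.

Next, let $p\in\cone(x,y)$. By~\eqref{eq:voronoi}, a shortest path from $x$ to $p$ visits only cells of points in $\cone(x,y)$. Thus, every cone is connected in $D$, and therefore so is every cluster.
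\end{proof}

\subsection{Soundness}

The only danger is that overlapping cones might form a large cluster. This cannot happen, because there are few witnesses near any point.

\begin{claim}\label{cl:small}
Every cluster of scale $i$ has diameter at most $\Lambda^{i+3}$.
\end{claim}
\begin{proof}
We use induction on $i$, taking singletons as the clusters of scale $-1$. Let $s=\Lambda^{i+2}$, which bounds the diameter of the clusters of scale $i-1$. If $(x,y)$ is a witness of scale $i$ and $p\in\cone(x,y)$, then~\ref{T1} gives
\[
\Lambda^{-2}d(x,p)\le f_p(x)-h(x)\le f_y(x)-h(x)\le 2\Lambda^i.
\]
So the cone lies within distance $2s$ of $x$.

Call two witnesses of scale $i$ \emph{linked} if their cones meet a common cluster of scale $i-1$. Their first points are then at distance at most $5s$. The witnesses of scale $i$ inside one cluster $Z$ of scale $i$ form a connected graph under this relation. Suppose that there are more than $k^2$ of them, and choose a connected set of $k^2+1$ witnesses. All their points lie in one ball of radius $(5k^2+1)s\le\Lambda^{i+3}$. This ball meets at most $k$ parts of $\cQ_i$, and each pair of parts has at most one witness, a contradiction.

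Hence $Z$ has at most $k^2$ witnesses of scale $i$. If it has none, it is a cluster of scale $i-1$. Otherwise, each point of $Z$ is within distance $3s$ of the first point of one of these witnesses. In both cases, the diameter of $Z$ is at most $(5k^2+6)s\le\Lambda^{i+3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:soundness}]
Let $x\ne y$, and choose a scale $i$ with $\Lambda^{i-1}<d(x,y)\le\Lambda^i$. Since $H\supseteq T$, two points in the same part of $\cQ_i$ are at distance at most $\Lambda^{i+6}$ in $H$. This settles the case where $x$ and $y$ lie in the same part.

Otherwise, their parts have a witness, so some cluster $Z$ of scale $i$ meets both parts. By Claim~\ref{cl:small}, $Z$ meets at most $k$ parts, and the edges of $H[Z]$ have length at most $\Lambda^{i+3}$. As $H[Z]$ is connected, we can go from the part of $x$ to the part of $y$ through at most $k$ parts, joined by edges of $H[Z]$. Using $T$ within each part, we obtain
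\[
d_H(x,y)\le k\Lambda^{i+6}+k\Lambda^{i+3}\le\Lambda^{i+7}\le\Lambda^8d(x,y).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lm:completion}}\label{subsec:completion}

Let $H$ be a graph on $X$ and $\cG$ a laminar family of nonempty proper subsets of $X$. The pair $(H,\cG)$ is \emph{c-planar} if $H$ has a plane drawing together with pairwise disjoint simple closed curves $\gamma_A$, $A\in\cG$, with the following properties. The curve $\gamma_A$ avoids the vertices and encloses exactly the vertices of $A$. Each edge meets each curve at most once, and then in a crossing. We use two known results.

\begin{theorem}[Fulek and T\'oth~\cite{FT}]\label{thm:FT}
Whether $(H,\cG)$ is c-planar can be decided in polynomial time.
\end{theorem}

\begin{theorem}[Cornelsen and Wagner~\cite{CW}]\label{thm:CW}
If $H$ is a connected planar graph, and both $H[A]$ and $H[X\setminus A]$ are connected for every $A\in\cG$, then $(H,\cG)$ is c-planar.
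\end{theorem}

We cannot simply take $\cG=\cF$, because a connected set of $\cF$ may have to separate other points, and then it does not fit in a disk. Instead, we draw curves around the pieces of its complement.

Let $H$ be a connected graph on $X$. For $Z\in\cF$, consider the hypergraph on $X\setminus Z$ whose hyperedges are the edges of $H$ and the sets of $\cF$ that are disjoint from $Z$. Its connected components are the \emph{lobes} of $Z$. Every edge leaving a lobe ends in $Z$, and every lobe has such an edge. We need two facts about sets $Z,Z'\in\cF$.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} If $Z\subseteq Z'$, then each lobe of $Z'$ is contained in a lobe of $Z$. Indeed, a hyperedge that avoids $Z'$ also avoids $Z$.
\item\label{L2} Suppose $Z\cap Z'=\varnothing$. Let $Y_0$ be the lobe of $Z$ containing $Z'$, and let $Y_0'$ be the lobe of $Z'$ containing $Z$. Then $Y_0\cup Y_0'=X$. Indeed, every lobe of $Z$ other than $Y_0$ is connected, and joined to $Z$, by hyperedges that avoid $Z'$, so it lies in $Y_0'$.
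\end{enumerate}
It follows that any two lobes, of the same set or of different sets, are nested, are disjoint, or together cover $X$. Fix $o\in X$. For each lobe $Y$, take whichever of $Y$ and $X\setminus Y$ does not contain $o$. These sets form a laminar family $\cG_H$.

Call $H$ \emph{extendable} if it has a planar supergraph on $X$ in which every set of $\cF$ is connected.

\begin{claim}\label{cl:extendable}
A connected graph $H$ is extendable if and only if $(H,\cG_H)$ is c-planar.
\end{claim}
\begin{proof}
Let $D$ be a supergraph showing that $H$ is extendable. Every lobe $Y$ of a set $Z$ is connected in $D$. So is $X\setminus Y$, which consists of $Z$ and the other lobes of $Z$. By Theorem~\ref{thm:CW}, $(D,\cG_H)$ is c-planar, and hence so is $(H,\cG_H)$.

Conversely, take a c-planar drawing, which we may assume polygonal, and view it on the sphere. For a lobe $Y$, let $\disk(Y)$ be the closed side of its curve that contains $Y$. The curves are disjoint, so inclusions between lobes carry over to their disks. For the same reason, two lobes that cover $X$ have disks that cover the sphere, and distinct lobes of one set have disjoint disks. Let $\Omega(Z)$ be the sphere minus the disks of the lobes of $Z$. This region is open and connected, and the vertices in it are exactly those of $Z$. By~\ref{L1} and~\ref{L2}, nested sets of $\cF$ have nested regions, and disjoint sets have disjoint regions.

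An edge of $H$ with both ends in $Z$ lies in $\Omega(Z)$, and an edge with no end in $Z$ avoids $\Omega(Z)$. An edge with exactly one end in $Z$ meets $\Omega(Z)$ in an arc starting at that end. Thus, the connected pieces of the drawing inside $\Omega(Z)$ correspond to the components of $H[Z]$.

We process the sets $Z\in\cF$ in order of increasing size, adding edges that have both ends in $Z$ and are drawn inside $\Omega(Z)$. An edge added for an earlier set either has this form or avoids $\Omega(Z)$, so the correspondence above still holds. As long as $Z$ is disconnected, some arc in the connected region $\Omega(Z)$ joins two different pieces and otherwise avoids the drawing. We continue the two ends of this arc alongside the pieces to vertices of $Z$, and add it as an edge. At the end, the graph is planar and every set of $\cF$ is connected.
\end{proof}

By Claim~\ref{cl:extendable} and Theorem~\ref{thm:FT}, extendability can be tested in polynomial time. If $T$ is not extendable, we stop. Otherwise, start with $H=T$. While some set of $\cF$ is disconnected in $H$, try all non-edges and add one that keeps $H$ extendable. Such a non-edge exists by the definition of extendability. Since $H$ stays planar, there are at most $3n$ iterations. This proves Lemma~\ref{lm:completion}.\qed

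\section{Constructing the Tree}\label{sec:tree}

We prove Theorem~\ref{thm:tree} by assigning heights from coarse scales to fine scales. A point that has received its height is a \emph{center}. The centers of one scale will be the roots of the parts in~\ref{T2}.

Let $C\subseteq X$ be a set of centers with heights $h$, and write $F_C(x)=\min_{a\in C}f_a(x)$. A center $a$ is \emph{$\mu$-competitive at $x$} if $f_a(x)\le F_C(x)+\mu$. A center $v\ne u$ is a \emph{$\mu$-exit} of a center $u$ if $f_v(u)\le f_{v'}(u)+\mu$ for every center $v'\ne u$.

\begin{definition}
The pair $(C,h)$ is an \emph{$(R,\mu,k)$-system} if $0<\mu\le R$ and:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} At every $x\in X$, at most $k$ centers are $\mu$-competitive.
\item\label{S2} Every center that is $\mu$-competitive at $x$ is within distance $R$ of $x$.
\item\label{S3} $f_z(a)>h(a)+\mu$ for all distinct $a,z\in C$.
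\end{enumerate}
\end{definition}

The margin $\mu$ protects a system against the centers added later. In the final tree, a new center will be joined to one of its exits, but we cannot predict which one. The following lemma makes sure that every sequence of exits leads almost straight to an old center. Throughout, $L=\lceil\log n\rceil$.

\begin{lemma}[Refinement]\label{lm:refine}
Let $(C,h)$ be an $(R,\mu,k)$-system, let $0<r\le\mu/100$, and let $q\ge1$ be an integer. Put
\[
K=\frac{100R}{\mu},\qquad b=\lfloor n^{1/q}\rfloor+1,\qquad \mu'=\frac{r}{10L^2b\,(20K)^{q+1}}.
\]
In time polynomial in $n$, $r/\mu'$, and the input length, we can add new centers, without changing the old heights, to obtain an $(r,\mu',k+60L)$-system in which:
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item\label{E1} Every $\mu'$-exit $v$ of a new center $u$ satisfies $d(u,v)\ge\mu'$ and $h(v)<h(u)$.
\item\label{E2} Let $u_0,\ldots,u_{s-1}$ be new centers and $u_s\in C$, where each $u_{i+1}$ is a $\mu'$-exit of $u_i$. Then
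\[
\sum_{i<s}d(u_i,u_{i+1})\le 2R\qquad\text{and}\qquad f_{u_s}(u_0)\le h(u_0)+\mu/10.
\]
\end{enumerate}
\end{lemma}

We first deduce Theorem~\ref{thm:tree}, and then prove the lemma in Section~\ref{subsec:refine}.

\subsection{Proof of Theorem~\ref{thm:tree}}

\paragraph{Parameters.}
Let $J=\lfloor\frac12\log\log L\rfloor=\Theta(\log\log\log n)$ and $K_0=100$. For $j\ge0$, define
\[
\kappa_j=\lceil\log K_j\rceil,\quad q_j=\bigl\lceil\sqrt{L/\kappa_j}\,\bigr\rceil,\quad b_j=\lfloor n^{1/q_j}\rfloor+1,\quad K_{j+1}=1000L^2b_j(20K_j)^{q_j+1}.
\]
If $\kappa_j\le L$, then $q_j+1\le3\sqrt{L/\kappa_j}$ and $\log b_j\le1+\sqrt{L\kappa_j}$. Hence $\kappa_{j+1}\le c\sqrt{L\kappa_j}$ for an absolute constant $c\ge3$. For large $n$, induction on $j\le J$ gives
\[
\kappa_j\le c^2L^{1-2^{-j}}\le c^2L\,2^{-\sqrt{\log L}}\le L/J^2.
\]
In particular, $K_J^J=n^{O(1/J)}$. Set
\[
k=1+60JL,\qquad \Lambda=\max\bigl\{2K_J^J,\ 100k^2,\ \lceil(3\Delta)^{1/J}\rceil\bigr\},\qquad R_j=\frac{\Delta}{\Lambda^j},\qquad \mu_j=\frac{100R_j}{K_j}.
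\]
Then $\Lambda=(n\Delta)^{O(1/J)}$, $R_J\le1/3$, and $R_{j+1}\le\mu_j/100$ for $j\le J$.

\paragraph{The heights.}
Let $C_0$ consist of an arbitrary point of height $0$. This is an $(R_0,\mu_0,1)$-system. For $j=0,\ldots,J-1$, apply Lemma~\ref{lm:refine} with $r=R_{j+1}$ and $q=q_j$; the resulting margin is $\mu'=\mu_{j+1}$. We obtain sets $C_0\subseteq\cdots\subseteq C_J$, where $C_j$ is an $(R_j,\mu_j,k)$-system. Since $R_J<1$, property~\ref{S2} implies that $C_J=X$ and that
\begin{equation}\label{eq:below}
h(x)=F_{C_J}(x)\le F_{C_j}(x)\qquad\text{for all $x\in X$ and $j\le J$.}
\end{equation}
Each application takes polynomial time, because $r/\mu'\le K_J=n^{O(1)}$ and all numbers that occur have a common denominator of polynomial length. Let $T=T_h$.

The next claim shows that $T$ connects every point to an almost lowest bidder in each $C_j$.

\begin{claim}\label{cl:owners}
For each $j\le J$, we can compute a map $\pi_j:X\to C_j$ that fixes every point of $C_j$ and satisfies, for all $x\in X$,
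\begin{equation}\label{eq:owner}
f_{\pi_j(x)}(x)\le h(x)+\mu_j/2\qquad\text{and}\qquad d_T(x,\pi_j(x))\le K_J^{J-j}R_j.
\end{equation}
\end{claim}
\begin{proof}
Let $\pi_J$ be the identity. Suppose that $\pi_j$ is given, where $j\ge1$, and put $A=K_J^{J-j}$. By~\eqref{eq:below}, \eqref{eq:owner}, and~\ref{S2}, we have $d(x,\pi_j(x))\le R_j$ for all $x$.

For $u\in C_j\setminus C_{j-1}$, let $pp'$ be the pair of least $d_h$-value with $\pi_j(p)=u$ and $\pi_j(p')\ne u$. It is the lightest edge across a cut, so it belongs to $T$. Call $v=\pi_j(p')$ the \emph{parent} of $u$. For every $v'\in C_j\setminus\{u\}$, the pair $uv'$ crosses the same cut. Therefore
\[
d_h(u,v)\le f_u(p)+d(p,p')+f_v(p')\le d_h(p,p')+\mu_j\le d_h(u,v')+\mu_j.
\]
Subtracting $h(u)$ shows that $v$ is a $\mu_j$-exit of $u$ in $C_j$. By~\ref{E1}, $d(u,v)\ge\mu_j$. Since also $R_j\ge\mu_j$, we get
\begin{equation}\label{eq:hop}
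d_T(u,v)\le 2AR_j+d(p,p')\le(2A+2)R_j+d(u,v)\le\frac{5AR_j}{\mu_j}\,d(u,v)=\frac{AK_j}{20}\,d(u,v).
\end{equation}

For $x\in X$, start at $u=\pi_j(x)$ and follow parents until reaching a point $a\in C_{j-1}$. This terminates because heights decrease, by~\ref{E1}. Set $\pi_{j-1}(x)=a$. By~\ref{E2},
\[
f_a(x)\le f_a(u)+d(u,x)\le f_u(x)+\mu_{j-1}/10\le h(x)+\mu_j/2+\mu_{j-1}/10\le h(x)+\mu_{j-1}/2.
\]
By~\ref{E2} and~\eqref{eq:hop}, we also have $d_T(x,a)\le AR_j+AK_jR_{j-1}/10\le AK_JR_{j-1}$.
\end{proof}

\paragraph{Proof of~\ref{T1}.}
Let $x\ne y$. Choose $j\in\{1,\ldots,J\}$ with $2R_j<d(x,y)\le2R_{j-1}$, and let $a=\pi_j(y)$. Then $d(a,x)>R_j$, so $a$ is not $\mu_j$-competitive at $x$. By~\eqref{eq:below} and~\eqref{eq:owner},
\[
h(x)+\mu_j<f_a(x)\le f_a(y)+d(x,y)\le h(y)+\mu_j/2+d(x,y).
\]
As $\mu_j/2=50R_{j-1}/(\Lambda K_j)\ge\Lambda^{-2}d(x,y)$, this gives $h(x)-h(y)\le(1-\Lambda^{-2})d(x,y)$.

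\paragraph{Proof of~\ref{T2}.}
Let $\cP_j$ be the partition into the sets $\pi_j^{-1}(a)$, $a\in C_j$. By~\eqref{eq:owner}, two points in one part are at distance at most $\Lambda R_j$ in $T$. If $d(x,y)\le R_{j+1}\le\mu_j/4$ and $a=\pi_j(y)$, then
\[
f_a(x)\le f_a(y)+\mu_j/4\le F_{C_j}(y)+3\mu_j/4\le F_{C_j}(x)+\mu_j.
\]
Thus, by~\ref{S1}, a ball of radius $R_{j+1}$ meets at most $k$ parts of $\cP_j$. If $\rho>R_1$, we use the one-part partition $\cP_0$. If $1\le\rho\le R_1$, we use $\cP_j$, where $R_{j+2}<\rho\le R_{j+1}$. In both cases, the distances in $T$ within a part are at most $\Lambda^3\rho$.\qed

\subsection{Proof of Lemma~\ref{lm:refine}}\label{subsec:refine}

Picture a ball of radius $t-h(a)$ around each center $a$, growing with the time $t$. Shortly before these balls reach a point $u$, we would like to make $u$ a center whose ball just touches them. This is reminiscent of moat growing~\cite{GW}. If the new ball is tiny compared with the ball that it touches, then the edge between their centers goes almost straight downhill, as~\ref{E2} requires.

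The difficulty is a near tie: $u$ may be about as close to another recently created ball, and it could then be joined to the wrong one. In that case, we let $u$ wait and try again with a much smaller ball. We use region growing~\cite{Awerbuch}, together with multiplicative reweighting in the style of Welzl~\cite{Welzl}, to ensure that every point waits fewer than $q$ times. Finally, small shifts of the heights, as in Miller, Peng, and Xu~\cite{MPX}, give~\ref{S1}.

\paragraph{Step 1: The sweep.}
Let
\[
M=\frac{r}{(20K)^{q+1}}\qquad\text{and}\qquad m=\frac{M}{bL},\qquad\text{so that}\qquad \mu'=\frac{m}{10L}.
\]
The time $t$ starts at $\min_{a\in C}h(a)-r$ and advances in \emph{steps} of length $m$. The steps are grouped into \emph{rounds} of $bL$ steps, so each round has length $M$. Let $F(x)$ be the lowest bid at $x$ among the centers that currently exist.

Points within distance $r/8$ of $C$ are \emph{exempt} and take no part in the sweep. Every other point is first \emph{asleep}, then \emph{awake}, and finally \emph{retired}. It has a \emph{weight}, initially $1$. The rules are as follows.
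\begin{itemize}
\item \textbf{Waking.} At the start of a round, every sleeping point $x$ with $F(x)-t\le r/4$ wakes up and records its \emph{price} $P(x)=F(x)$. The price never changes. The \emph{radius} of $x$ at time $t$ is $g_t(x)=P(x)-t$.

\item \textbf{Winning and grazing.} When a center $u$ is created, it \emph{wins} every awake point $x$ with $f_u(x)\le P(x)-m$, and these points retire. It \emph{grazes} every awake point $x$ with $P(x)-m<f_u(x)\le P(x)+m$.

\item \textbf{Waiting.} An awake point $x$ is \emph{ready} at time $t$ if $10K\,g_t(x)\le g_{t'}(x)$, where $t'$ is the latest time at which $x$ woke up or was grazed.

\item \textbf{Creating centers.} In each step, we examine the points one by one. If the current point $u$ is ready, its proposed height is
\[
h(u)=t-g_t(u)=P(u)-2g_t(u).
\]
We create the center $u$ with this height if the total weight of the points it would graze is at most $1/b$ times the total weight of the points it would win.

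\item \textbf{Reweighting.} At the end of a round, we multiply by $b$ the weight of every awake point that was grazed at least once in that round.
\end{itemize}

\begin{claim}\label{cl:retire}
Every non-exempt point eventually retires. While it is awake, its radius lies in $[m,r/4]$.
\end{claim}
\begin{proof}
We make three observations.

First, the total weight of the sleeping and awake points never exceeds $n$. Indeed, the weight grazed in a round is at most $1/b$ times the weight that retires in that round, so reweighting adds less than has been removed.

Second, a point has radius at least $r/8$ when it wakes up. No point wakes at the start of the first round. A ready point has radius at most $r/(40K)$, and its price is at least its current value of $F$. So, if $F_0$ denotes $F$ at the start of a round, every center $u$ created in that round satisfies
\[
f_u(x)\ge F_0(u)-\frac{r}{20K}+d(u,x)\ge F_0(x)-\frac{r}{20K}.
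\]
Thus, $F(x)-t$ drops by at most $M+r/(20K)\le r/8$ in one round.

Third, suppose that $u$ is ready at the start of a round and that $g_t(u)\ge m$ throughout the round. We show that $u$ is won or grazed in this round. Otherwise, $u$ stays ready for all $bL$ steps and is never created, since it would win itself. When $u$ is examined in step $s$ of the round, let $W_s'$ be the weight that it would win, and let $W_s$ be the weight that it would win or graze. The creation rule gives $W_s>(1+1/b)W_s'$, and we have $W_s'\ge1$. The proposed height of $u$ rises by $2m$ in each step. No point wakes or changes weight within the round, so $W_{s+1}\le W_s'$. Hence
\[
W_1>(1+1/b)^{bL}\ge2^L\ge n,
\]
contradicting the first observation.

Every non-exempt point $x$ eventually wakes, since $F(x)$ never increases. Suppose that $x$ is still awake after exactly $i<q$ rounds in which it was grazed. Let $\gamma$ be its radius at its latest graze, or at waking if $i=0$, and assume inductively that $\gamma\ge(r/8)(20K)^{-i}$. Then $\gamma/(20K)\ge2M$. Unless $x$ is won or grazed earlier, it is ready at the start of a round that ends while its radius is still at least
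\[
\frac{\gamma}{10K}-2M\ge\frac{\gamma}{20K}\ge m.
\]
By the third observation, $x$ is won or grazed by the end of that round. This continues the induction. Finally, $x$ cannot remain awake after $q$ rounds in which it was grazed, since its weight would be $b^q>n$. So $x$ retires before its radius falls below $m$.
\end{proof}

In particular, a new center wins itself and so is created only once. Each point is awake for at most $r/m$ steps. By skipping the rounds in which no point is awake, we can run the sweep within the stated time bound.

We write $\hat h$ and $\hat f$ for the heights and bids at the end of the sweep. The waiting rule has the following consequence.

\begin{claim}\label{cl:far}
Let $u$ be a new center, created with radius $g$, and let $v\ne u$ be any center at the end of the sweep. Then $\hat f_v(u)>P(u)-m$. Moreover, if $\hat f_v(u)\le P(u)+m/2$, then $d(u,v)\ge5Kg$.
\end{claim}
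\begin{proof}
Let $t$ be the time at which $u$ is created. Recall that $10Kg\le r/4$, and that the height of a new center is at most its creation time. There are three cases.

\emph{The center $v$ existed when $u$ woke up, at time $t'$.} Then $\hat f_v(u)\ge P(u)$. If $v\in C$, then $d(u,v)>r/8\ge5Kg$ because $u$ is not exempt. If $v$ is new, then
\[
d(u,v)=\hat f_v(u)-\hat h(v)\ge P(u)-t'\ge10Kg.
\]

\emph{The center $v$ was created at a time $t'$, after $u$ woke up and before $u$ was created.} It did not win $u$, so $\hat f_v(u)>P(u)-m$. If $\hat f_v(u)\le P(u)+m/2$, then $v$ grazed $u$. Since $u$ is ready at time $t$,
\[
d(u,v)>P(u)-m-t'\ge10Kg-m\ge5Kg.
\]

\emph{The center $v$ was created after $u$, at a time $t'\ge t$.} We show that $\hat f_v(u)>P(u)+m/2$. Suppose not. Since $\hat h(u)+P(u)=2t$ and $\hat h(v)+P(v)=2t'$, we have
\[
\hat f_u(v)-P(v)=\hat f_v(u)-P(u)-2(t'-t)\le m/2-2(t'-t).
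\]
If $t'=t$, then $v$ was awake when $u$ was created, and $u$ won or grazed it. So $v$ was not ready later in the same step, a contradiction. If $t'\ge t+m$, then $\hat f_u(v)<P(v)-m$. This is impossible if $v$ woke up after $u$ was created, by the definition of $P(v)$. Otherwise, $u$ won $v$, which is again a contradiction.
\end{proof}

\paragraph{Step 2: Shifting the heights.}
For each new center $u$, we choose $\xi_u\in\{0,\ldots,L\}$ and set $h(u)=\hat h(u)-\xi_u\mu'$. Each height falls by at most $m/10$. From now on, $h$ and $f$ refer to the shifted heights.

\begin{claim}\label{cl:shift}
We can choose the shifts in polynomial time so that at most $60L$ new centers are $\mu'$-competitive at any point.
\end{claim}
\begin{proof}
We may assume that there are more than $60L$ new centers. Choose the shifts independently, with $\Pr[\xi_u\ge i]=2^{-i}$ for $0\le i\le L$. Then
\[
\Pr[\xi_u\ge i-2]\le4\Pr[\xi_u\ge i]+2^{1-L}\qquad\text{for every integer $i$.}
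\]
Fix $x$, and let $N(\beta)$ be the number of new centers with $f_u(x)\le\beta$. Take the least $\beta$ with $\mathbb{E}N(\beta)\ge2L$. Summing the inequality above over the new centers gives
\[
\mathbb{E}N(\beta+\mu')\le4\,\mathbb{E}N(\beta-\mu')+2\le10L.
\]
Both $N(\beta)$ and $N(\beta+\mu')$ are sums of independent indicators. Hence $\Pr[N(\beta)=0]\le e^{-2L}$, and the Chernoff bound gives $\Pr[N(\beta+\mu')\ge60L]\le2^{-60L}$. If neither event occurs, the claim holds at $x$.

The probabilities of these events, summed over all $x$, are less than $1$. Given any partial choice of the shifts, they can be computed exactly by dynamic programming. The method of conditional expectations therefore finds suitable shifts.
\end{proof}

It remains to check the five properties in Lemma~\ref{lm:refine}.

\paragraph{Property~\ref{S1}.}
Adding centers can only lower the lowest bid. Hence an old center that is now $\mu'$-competitive at $x$ was $\mu$-competitive at $x$ before. There are at most $k$ such centers, and Claim~\ref{cl:shift} bounds the new ones.

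\paragraph{Property~\ref{E1}.}
Let $u$ be a new center created with radius $g$, and let $v$ be a $\mu'$-exit of $u$. The center that determined the price of $u$ still bids at most $P(u)$. So $f_v(u)\le P(u)+\mu'$, and $\hat f_v(u)\le P(u)+m/2$. By Claim~\ref{cl:far}, $d(u,v)\ge5Kg\ge\mu'$. Furthermore,
\begin{equation}\label{eq:loss}
f_v(u)-h(u)\le2g+\mu'+m/10\le3g\le\min\{d(u,v)/K,\ r\}.
\end{equation}
In particular, $h(v)\le h(u)-(1-1/K)\,d(u,v)<h(u)$.

\paragraph{Property~\ref{E2}.}
Write $a=u_s$, and put
\[
\ell_i=\sum_{j=i}^{s-1}d(u_j,u_{j+1}),\qquad e_i=h(a)+\ell_i-h(u_i)=\sum_{j=i}^{s-1}\bigl(f_{u_{j+1}}(u_j)-h(u_j)\bigr).
\]
We prove by downward induction on $i$ that $\ell_i\le2R$ and $e_i\le\mu/10$. This is trivial for $i=s$. For $i<s$, the induction hypothesis and~\eqref{eq:loss} give
\[
e_i\le r+\ell_{i+1}/K\le\mu/100+\mu/50\le\mu/10.
\]
Since $u_i$ is new, $h(u_i)\le P(u_i)\le F_C(u_i)$. Therefore
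\begin{equation}\label{eq:descent}
f_a(u_i)\le h(a)+\ell_i=h(u_i)+e_i\le F_C(u_i)+\mu/10.
\end{equation}
So $a$ is $\mu$-competitive at $u_i$ in the old system, and $d(a,u_i)\le R$. It follows that
\[
\ell_i=h(u_i)-h(a)+e_i\le d(a,u_i)+e_i\le2R.
\]
This completes the induction. Taking $i=0$ here and in~\eqref{eq:descent} gives~\ref{E2}.

\paragraph{Property~\ref{S3}.}
Let $u$ be a new center and $z\ne u$ any center. By Claims~\ref{cl:retire} and~\ref{cl:far}, $\hat f_z(u)>P(u)-m\ge\hat h(u)+m$. Hence $f_z(u)>h(u)+\mu'$.

Now let $a\in C$. The old centers satisfy~\ref{S3} at $a$ with the larger margin $\mu$. For a new center $z$, we show that
\begin{equation}\label{eq:old}
f_z(a)-h(a)\ge\min\{\mu/2,\ d(z,a)\}.
\end{equation}
Follow exits from $z$ until reaching some $a'\in C$. If $a'=a$, then $h(z)>h(a)$ by~\ref{E1}, which gives~\eqref{eq:old}. If $a'\ne a$, then~\ref{E2} and property~\ref{S3} of the old system give
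\[
f_z(a)\ge f_{a'}(z)-\mu/10+d(z,a)\ge f_{a'}(a)-\mu/10>h(a)+\mu/2.
\]
Since $z$ is not exempt, $d(z,a)>r/8$. So the right side of~\eqref{eq:old} exceeds $\mu'$.

\paragraph{Property~\ref{S2}.}
Let $z$ be $\mu'$-competitive at $x$. Suppose first that $x$ is not exempt, and that it woke up at time $t$. Some center won $x$, so
\[
\hat f_z(x)\le P(x)-m+\mu'+m/10<P(x).
\]
Thus, $z$ was created after $x$ woke up, and $\hat h(z)\ge t-r/4$ by Claim~\ref{cl:retire}. Therefore $d(z,x)<P(x)-t+r/4\le r/2$.

Finally, suppose that $d(x,a)\le r/8$ for some $a\in C$. Then
\[
f_z(a)\le f_z(x)+r/8\le f_a(x)+\mu'+r/8\le h(a)+r/2.
\]
As $r/2<\mu/2$, property~\ref{S3} of the old system and~\eqref{eq:old} imply that $d(z,a)\le r/2$. Hence $d(z,x)\le r$. This completes the proof of Lemma~\ref{lm:refine}, and with it the proofs of Theorems~\ref{thm:tree} and~\ref{thm:main}.\qed

\begin{thebibliography}{99}
\small

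\bibitem{Awerbuch}
B.~Awerbuch. Complexity of network synchronization. \emph{J. ACM}, 32(4), 1985.

\bibitem{BIS}
M.~B\u{a}doiu, P.~Indyk, and A.~Sidiropoulos. Approximation algorithms for embedding general metrics into trees. In \emph{SODA}, 2007.

\bibitem{Buneman}
P.~Buneman. The recovery of trees from measures of dissimilarity. In \emph{Mathematics in the Archaeological and Historical Sciences}, 1971.

\bibitem{BCFHHR}
C.~Busch, D.~Q. Chen, A.~Filtser, D.~Hathcock, D.~E. Hershkowitz, and R.~Rajaraman. One tree to rule them all: Poly-logarithmic universal Steiner tree. In \emph{FOCS}, 2023.

\bibitem{CCLMST}
H.-C. Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. In \emph{SODA}, 2024.

\bibitem{ChenTan}
Y.~Chen and Z.~Tan. Paths and intersections: Recognizing outerplanar metrics. arXiv:2606.25827, 2026.

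\bibitem{CDNRV}
V.~Chepoi, F.~F. Dragan, I.~Newman, Y.~Rabinovich, and Y.~Vax\`es. Constant approximation algorithms for embedding graph metrics into trees and outerplanar graphs. \emph{Discrete Comput. Geom.}, 47(1), 2012.

\bibitem{CW}
S.~Cornelsen and D.~Wagner. Completely connected clustered graphs. \emph{J. Discrete Algorithms}, 4(2), 2006.

\bibitem{DKKLLW}
A.~Dhar, D.~Kar, S.~Kisfaludi-Bak, H.~Le, B.~Lewandowski, and K.~W\k{e}grzycki. Metric planarity testing is hard. arXiv:2610.15682, 2026.

\bibitem{Filtser}
A.~Filtser. Steiner point removal with distortion $O(\log k)$, using the Noisy-Voronoi algorithm. arXiv:1808.02800, 2018.

\bibitem{FT}
R.~Fulek and C.~D. T\'oth. Atomic embeddability, clustered planarity, and thickenability. \emph{J. ACM}, 69(2), 2022. arXiv:1907.13086.

\bibitem{GW}
M.~X. Goemans and D.~P. Williamson. A general approximation technique for constrained forest problems. \emph{SIAM J. Comput.}, 24(2), 1995.

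\bibitem{JLNRS}
L.~Jia, G.~Lin, G.~Noubir, R.~Rajaraman, and R.~Sundaram. Universal approximations for TSP, Steiner tree, and set cover. In \emph{STOC}, 2005.

\bibitem{KKN}
L.~Kamma, R.~Krauthgamer, and H.~L. Nguyen. Cutting corners cheaply, or how to remove Steiner points. \emph{SIAM J. Comput.}, 44(4), 2015.

\bibitem{LTY}
H.~Le, H.~Tierno, and S.~Yang. Planar embedding of Okamura--Seymour quasimetrics in polynomial time with an application to distributed SSSP. arXiv:2606.31192, 2026.

\bibitem{Mat}
J.~Matou\v{s}ek, editor. Open problems on embeddings of finite metric spaces. Problem collection, 2002.

\bibitem{MPX}
G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.

\bibitem{SH}
M.~I. Shamos and D.~Hoey. Closest-point problems. In \emph{FOCS}, 1975.

\bibitem{Toussaint}
G.~T. Toussaint. The relative neighbourhood graph of a finite planar set. \emph{Pattern Recognition}, 12(4), 1980.

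\bibitem{Welzl}
E.~Welzl. Partition trees for triangle counting and other range searching problems. In \emph{SoCG}, 1988.

\end{thebibliography}
\end{document}
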